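# Almost every sphere has exotic smooth structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dimensions $n$ in which $S^n$ has a unique smooth structure have density zero, and that almost every stable stem contains $3$-torsion. We also prove that, at every prime $p$, the average $p$-rank of the first $n$ stable stems grows faster than any power of $\log n$. The main tool is a quantitative periodicity theorem, in which the period of a $v_h$ self-map is linear in the length of the spectrum.

## 1. Introduction

Let $\pi_n$ be the $n$-th stable stem, let $\operatorname{rk}_p G=\dim_{\mathbb F_p}G/pG$, and let $\Theta_n$ be the Kervaire–Milnor group of homotopy $n$-spheres. "Almost all" means outside a set of natural density zero.

### Previous results

Wang and Xu developed their $RP^\infty$ technique to determine individual stems [WX1, WX2]. Its main application is that $S^1,S^3,S^5,S^{61}$ are the only odd-dimensional spheres with a unique smooth structure. They conjectured that, for $n\ge5$, exotic spheres exist unless $n\in\{5,6,12,56,61\}$.

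In even dimensions the evidence comes from particular periodic families. Exotic spheres exist in more than half of all even dimensions, by Behrens–Hill–Hopkins–Mahowald [BHHM] and Behrens–Mahowald–Quigley [BMQ]. Exotic spheres that bound no parallelizable manifold exist in at least $100$ residue classes modulo $192$ [BBQ, BQ]. Hou, Kong and Xu recently proved a density-one theorem for $\mathbb{CP}^n$ [HKX]. To my knowledge, no such theorem was known for spheres, nor was it known that almost all $\pi_n$ are nonzero.

On size, Oka showed that $\max_{i\le n}\operatorname{rk}_p\pi_i\gtrsim\log\log n$ for $p\ge5$ [Ok]. Burklund [Bu1] observed that the best lower bound for the *average* rank was a constant, and posed the challenge of improving it. Burklund, Carmeli, Hahn, Levy, Schlank and Yanovski have announced that $\sum_{i=n}^{n+C}\operatorname{rk}_p\pi_i\to\infty$ for some $C$ [BHLS, Introduction]. That statement gives no rate and does not isolate individual stems.

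### New results

**Theorem A.** *Let $p$ be odd, $k\in\{2,3,4\}$ and $\delta>0$. Then $\operatorname{rk}_p\pi_n\ge(\log n)^{1-\delta}$ for almost all $n\equiv-k\pmod{2p-2}$.*

**Corollary B.** *Let $\delta>0$. For almost all $n$, the group $\pi_n$ has an element of order $3$, and*
$$|\Theta_n|\ge 3^{(\log n)^{1-\delta}}.$$
*In particular, the dimensions in which $S^n$ has a unique smooth structure have density zero.*

*Proof.* At $p=3$, Theorem A covers $n\equiv0,1,2\pmod 4$. In these degrees the image of $J$ has no odd torsion, and $\Theta_n\to\operatorname{coker}J$ has cokernel of order at most $2$ [KM]. For $n\equiv3\pmod4$, the image of $J$ has order divisible by $3$ [Ad], and the order of $bP_{n+1}\subset\Theta_n$ grows at least exponentially [KM]. ∎

**Theorem C.** *For every prime $p$ and every $N$,*
$$\frac1{n(\log n)^N}\sum_{i\le n}\operatorname{rk}_p\pi_i\longrightarrow\infty .$$

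Both theorems rest on the following refinement of the Hopkins–Smith periodicity theorem. We say that a spectrum is *built from* certain spectra if it has a finite filtration with those layers.

**Theorem D.** *Let $V$ be a finite $p$-local spectrum of type $h\ge1$, and let $R\ge1$. There is a constant $C$ with the following property. Suppose that $p^R\cdot\mathrm{id}_X=0$ and that $X$ is a retract of a spectrum built from $\ell$ spectra of the form $V\otimes Z$. Then $X$ has a self-map inducing multiplication by $v_h^N$ on $BP_*X$, where $N\le C\ell$ is a power of $p$.*

Linear dependence is optimal, since $v_2^{p^a}$ is invariant modulo $(p,v_1^\ell)$ only if $\ell\le p^a$. One consequence (Proposition 4.3) is that for odd $p$ there is a $c$ such that $\beta_{sp^a/j}$ is a permanent cycle whenever $1\le j\le p^{a-c}$. Oka's range, for $p\geq5$, is $j\lesssim 2^ap$ [Ok]; see [Lin] for further work at height two and $p\ge5$. Our applications require the prime $3$ and higher heights.

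We do not prove the Wang–Xu conjecture: the exceptional set in Corollary B is not shown to be finite. We do not compute the constants.

**Outline.** Sections 2–4 prove Theorem D and construct many generalized Moore spectra. Theorem C follows by counting (§5). Linearity means that Greek letter elements of each $p$-adic scale occupy a fixed proportion of the degrees in a residue class, so that all scales together occupy almost all of them (§7). Section 6 supplies the estimates showing that enough of these elements are nonzero.

**Conventions.** From now on spectra are $p$-local. We put $q=2p-2$ and $e_h=(p^h-1)/(p-1)$, so $|v_h|=qe_h$. Unit maps are denoted $\eta$, and suspensions are often suppressed.

The *free algebra on a pointed object* $\mathbb 1\to E$ is given by the left adjoint of the forgetful functor that remembers the unit. This construction commutes with monoidal left adjoints. Applying it to the sequence $\mathbb 1\to E= E=\cdots$ gives an increasing *arity filtration*, whose associated graded is the ordinary free algebra on $E/\mathbb 1$. We use [Lu] for general facts about $\mathbb E_n$-algebras.

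## 2. Lifting powers in a filtered ring

A filtered spectrum is a sequence $\cdots\to X^1\to X^0\to X^{-1}\to\cdots$, with $\mathrm{gr}^sX=X^s/X^{s+1}$. A *filtered ring* means an $\mathbb E_4$-algebra $\Phi$ for Day convolution such that $\mathrm{gr}^s\Phi=0$ for $s<0$.

In a commutative ring, $x\equiv x'\pmod I$ implies $x^{p^{a+r}}\equiv x'^{\,p^{a+r}}\pmod{(p^r,I^{p^a})}$. The next theorem is a homotopical version of this congruence. Its proof uses a James construction and a James–Hopf operation, in the spirit of [DHS].

**Theorem 2.1.** *Let $\Phi$ be a filtered ring and let $w\in\pi_d\,\mathrm{gr}^0\Phi$, with $d$ even. Let $j=p^a$ and $r\geq1$, and let $m$ be a positive multiple of $p^{a+r}$. There is a class*
$$z\in\pi_{md}(\Phi^0/\Phi^j\otimes S/p^r)$$
*with the following property. If $\Phi\to\Psi$ is a map of filtered rings and the image of $w$ lifts to $\tilde w\in\pi_d\Psi^0$, then $z$ maps to the reduction of $\tilde w^m$ in $\pi_{md}(\Psi^0/\Psi^j\otimes S/p^r)$.*

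*Proof.* By Lucas's theorem, $\binom{m-1}{j-1}$ is a $p$-local unit, and so is $\binom kj$ for $j\le k<2j$. Also $p^r$ divides $\binom mj=\frac mj\binom{m-1}{j-1}$.

Let $\mathcal C$ be the category of filtered $\Phi$-modules, with unit $\mathbb 1=\Phi$. It is stable and presentably $\mathbb E_3$-monoidal. So its homotopy category is symmetric monoidal, and tensor products of $\mathbb E_1$-algebras are $\mathbb E_1$-algebras. Put $X(i)^s=X^{s-i}$, so that $[\Sigma^n\mathbb 1(i),X]=\pi_nX^i$. We write $\tau$ for the structure maps $X^{s+1}\to X^s$ and for the resulting map $\mathbb 1\to\mathbb 1(1)$.

*Step 1: a James construction.* Let $Q$ be the cofiber of $\tau:\mathbb 1\to\mathbb 1(1)$, so $Q^s=\mathrm{gr}^{s-1}\Phi$. Let $Y=\Sigma^d\mathbb 1(1)$, with generator $y\in\pi_dY^1$. Regard $w$ as a map $Y\to Q$, and put
$$E=\mathrm{fib}\big(Y\oplus\mathbb 1(1)\to Q\big),$$
with projections $\pi:E\to Y$ and $\rho:E\to\mathbb 1(1)$. The fiber of $\pi$ is a map $\iota:\mathbb 1\to E$ with $\rho\iota=\tau$. Since $Q^0=0$, there is a unique $W\in\pi_dE^0$ such that
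$$\pi W=\tau y,\qquad \rho W=0 .$$

Let $B$ be the free $\mathbb E_1$-algebra on the pointed object $(E,\iota)$. Its arity filtration satisfies $B_k/B_{k-1}=Y^{\otimes k}$. The sequence $\mathbb 1\to\mathbb 1(1)\to\mathbb 1(2)\to\cdots$ is an algebra in $\mathrm{Fun}(\mathbb N,\mathcal C)$. Hence $\rho$ extends to compatible multiplicative maps $\rho_k:B_k\to\mathbb 1(k)$.

*Step 2: a divided derivative.* Let $T(Y)=\bigoplus_iY^{\otimes i}$ be the tensor algebra. The pointed map $(\mathrm{id},\pi):E\to E\oplus Y$ extends to an algebra map $\Delta:B\to B\otimes T(Y)$ that respects the total arity filtration. Its component in $B\otimes Y^{\otimes j}$ lowers the arity of $B$ by $j$. It therefore induces
$$\partial:B/B_{j-1}\to B\otimes Y^{\otimes j}.$$

On the associated graded for arity, $\Delta(y)=y\otimes1+1\otimes y$. These two terms commute because $d$ is even. So $\partial$ is multiplication by $\binom kj$ on the layer $Y^{\otimes k}$, and it restricts to an equivalence $B_{2j-1}/B_{j-1}\simeq B_{j-1}\otimes Y^{\otimes j}$.

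All the remaining layers of the source and target of $\partial$ have the form $Y^{\otimes k}$ with $k\ge2j$. The colimit-preserving functor $L(X)=X^0/X^{2j}\otimes S/p^r$ annihilates these layers, because $\mathrm{gr}^sY^{\otimes k}=0$ for $s<k$. We obtain a cofiber sequence
$$L(B_{j-1})\to L(B)\xrightarrow{\ \partial\ }L(B\otimes Y^{\otimes j}).$$

*Step 3: the class $z$.* We have $\Delta(W)=W\otimes1+1\otimes\tau y$, and again the two terms commute. Hence
$$\partial(W^m)=\binom mj\,W^{m-j}\otimes(\tau y)^j .$$
This is divisible by $p^r$, so the image of $W^m$ in $\pi_{md}L(B)$ lifts to a class $Z\in\pi_{md}L(B_{j-1})$. Now
$$L(\mathbb 1(j-1))=\Phi^{1-j}/\Phi^{j+1}\otimes S/p^r=\Phi^0/\Phi^{j+1}\otimes S/p^r .$$
Define $z$ to be the reduction modulo $\Phi^j$ of $(-1)^{j-1}\binom{m-1}{j-1}^{-1}\rho_{j-1}(Z)$.

*Step 4: base change.* The constructions of Step 1 commute with base change to $\Psi$. Over $\Psi$, the generator $y$ lifts to a class in $\pi_dE^1$, again called $y$, with $\rho y=-\tilde w$. Thus $E=\mathbb 1\oplus Y$ and $B_k=\bigoplus_{i\le k}Y^{\otimes i}$. The uniqueness of $W$ gives $W=\tilde w+\tau y$.

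Since $B_{j-1}\to B$ is now split injective, the image of $Z$ must be $\sum_{i<j}\binom mi\tilde w^{m-i}(\tau y)^i$. Applying $\rho_{j-1}$ gives
$$\sum_{i<j}(-1)^i\binom mi\tilde w^m=(-1)^{j-1}\binom{m-1}{j-1}\tilde w^m .\qquad∎$$

## 3. Passing to Adams towers

Let $A$ be an $\mathbb E_4$-ring whose underlying spectrum is finite, and let $\varphi:F\to S$ be the fiber of its unit. Write $\varphi^s:F^{\otimes s}\to S$ for the tensor power and $S/\varphi^s$ for its cofiber. We compare this tower with a filtered ring. The argument adapts Burklund's method in [Bu2].

**Proposition 3.1.** *There are a filtered ring $\Phi$ with $\Phi^0=S$ and maps under $S$*
$$S/\varphi^5\to\mathrm{gr}^0\Phi,\qquad \Phi^0/\Phi^s\to S/\varphi^s\quad(s\ge1).$$

*Proof.* Let $J\to\mathbb 1$ be a map in a stable presentably symmetric monoidal category. Let $U=(\cdots\to0\to J\to\mathbb 1=\mathbb 1=\cdots)$, with $U^1=J$. This is a pointed filtered object. Let $\Phi(J)$ be the free $\mathbb E_4$-algebra on it. For $m\ge1$, its layer of arity $m$ is
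$$D_m=\big(\mathrm{Conf}_m(\mathbb R^4)_+\otimes(U/\mathbb 1)^{\otimes m}\big)_{h\Sigma_m}.$$

Let $J(i)$ denote the filtered object equal to $J$ in weights $\le i$ and to zero above. Then $U/\mathbb 1$ is the cofiber of $J(0)\to J(1)$. So the weight $s$ part of $(U/\mathbb 1)^{\otimes m}$ vanishes unless $1\le s\le m$, and in that case it is built from objects $\Sigma^iJ^{\otimes m}$ with $0\le i\le m-1$. The space $\mathrm{Conf}_m(\mathbb R^4)/\Sigma_m$ is equivalent to a finite complex of dimension $3(m-1)$. Therefore:

(∗) $D_m^s=0$ unless $1\le s\le m$, and $D_m^s$ is built from objects $\Sigma^iJ^{\otimes m}$ with $0\le i\le4(m-1)$.

Take $\Phi=\Phi(F^{\otimes5})$. By (∗), $\Phi^s=S$ for $s\le0$. The map $U\to\Phi$ gives $S/\varphi^5\to\mathrm{gr}^0\Phi$. It remains to show that $\Phi^s\to S\to S/\varphi^s$ is null.

Let $\mathcal P$ be the category of additive presheaves of spectra on finite spectra, with Day convolution (cf. [Ps, §2]). The Yoneda functor $\nu$ is symmetric monoidal, and $\mathrm{map}(\nu X,\nu Z)=\tau_{\ge0}\mathrm{map}(X,Z)$. There is a symmetric monoidal left adjoint $\mathcal P\to\mathrm{Sp}$ sending $\nu X$ to $X$. Let $\tilde\varphi:\tilde F\to\nu S$ be the fiber of $\nu S\to\nu A$. It suffices to prove
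$$\pi_0\,\mathrm{map}\big(\Phi(\tilde F^{\otimes5})^s,\ \nu S/\tilde\varphi^s\big)=0. \tag{3.1}$$

We claim that $\mathrm{map}(\tilde F^{\otimes b},\nu(A\otimes Z))$ is $b$-connective for finite $Z$. It is the total cofiber of the $b$-cube
$$I\mapsto\tau_{\ge0}\mathrm{map}_A(A\otimes A^{\otimes I},A\otimes Z).$$
The map $A\to A\otimes A$ is a split inclusion of $A$-modules. So this cube has the form $I\mapsto\bigoplus_{I'\subset I}N_{I'}$, with connective spectra $N_{I'}$ and with projections as maps. Its total cofiber is $\Sigma^bN_{\{1,\dots,b\}}$, which proves the claim.

The object $\nu S/\tilde\varphi^s$ is the limit of the $\nu(A^{\otimes I})$ over nonempty $I\subset\{1,\dots,s\}$. Thus it is built from the objects $\Sigma^{1-|I|}\nu(A^{\otimes I})$. By (∗) and the claim, for $m\ge s$ the connectivity of $\mathrm{map}(D_m^s,\nu S/\tilde\varphi^s)$ is at least
$$5m-4(m-1)-(s-1)\ge5 .$$
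Passing to the limit over the arity filtration loses at most one. This proves (3.1). ∎

Applying Theorem 2.1 to $\Phi$, with $\Psi=\Phi\otimes T$, gives the following.

**Corollary 3.2.** *Let $w\in\pi_d(S/\varphi^5)$ with $d$ even, and let $j,r,m$ be as in Theorem 2.1. There is a class $z\in\pi_{md}(S/\varphi^j\otimes S/p^r)$ with the following property. If $T$ is an $\mathbb E_4$-ring and $w\otimes1=\eta\otimes w_T$ in $\pi_d(S/\varphi^5\otimes T)$ for some $w_T\in\pi_dT$, then $z\otimes1=\eta\otimes w_T^m$.*

## 4. Linear periodicity

For each $h\ge1$, fix a finite $\mathbb E_4$-ring $A_h$ of type $h$. These exist by [Bu2, Theorem 1.3]. Let $\varphi_h$ be the fiber of its unit. We also use that $BP$ is an $\mathbb E_4$-ring [BM].

For a map $\phi:G\to S$, call $X$ *$\phi$-null* if $\phi\otimes X=0$. Equivalently, $X\to S/\phi\otimes X$ has a retraction. This property is preserved by retracts, sums, and tensoring with any spectrum. An extension of a $\phi$-null spectrum by a $\phi'$-null spectrum is $(\phi\otimes\phi')$-null.

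The *$h$-length* of $X$ is the least $\ell$ for which $X$ is $\varphi_h^\ell$-null. It is subadditive in cofiber sequences, and it is at most $1$ on $A_h\otimes Z$. By the thick subcategory theorem [HS], it is finite on every finite spectrum of type at least $h$.

Fix $h$, and write $A=A_h$ and $\varphi=\varphi_h:F\to S$.

**Lemma 4.1.** *There are a power $e$ of $p$ and classes $w\in\pi_{e|v_h|}(S/\varphi^5)$ and $w_A\in\pi_{e|v_h|}A$ such that $A/w_A$ has type greater than $h$, and $w\otimes1=\eta\otimes w_T$ for $T=A$ and $T=BP$. Here $w_{BP}=v_h^e$.*

*Proof.* Put $X=S/\varphi^5$. By [HS, Theorem 9], for some power $e$ of $p$ there are self-maps $f$ of $X$ and $f'$ of $A$ that induce $v_h^e$ on $K(h)_*$ and zero on $K(i)_*$ for all finite $i\ne h$. Put $w_A=f'\eta$.

In the ring $\pi_*(\mathrm{End}(X)\otimes T)$, the elements $f\otimes1$ and $1\otimes w_T$ commute. Their difference has nilpotent $K(i)$-Hurewicz image for all $0\le i\le\infty$, so it is nilpotent [HS, Theorem 3]. Since $p$ is also nilpotent in this ring, their $p^N$-th powers agree for large $N$. Replace $e,f,w_A$ by $ep^N,f^{p^N},w_A^{p^N}$, and put $w=f\eta$. ∎

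Fix $R\ge1$. Let $\mathcal N_a$ be the full subcategory of the homotopy category consisting of the spectra of $h$-length at most $p^a$ whose identity map is killed by $p^R$.

**Theorem 4.2.** *There are constants $c_h,C_h$, depending on $h$ and $R$, and natural self-maps $f_a$ on $\mathcal N_a$ for $a\ge0$, commuting with suspension, such that:*

1. *$f_a$ induces multiplication by $v_h^{p^{a+c_h}}$ on $BP$-homology;*
2. *if $b\ge a$, then $f_b^{\,p^{a+R}}=f_a^{\,p^{b+R}}$ on $\mathcal N_a$;*
3. *for $X\in\mathcal N_a$ and $l\ge1$, the cofiber $X/f_a^{\,l}$ has $(h+1)$-length at most $C_hp^a(l+p^a)$.*

Part (1) implies Theorem D, because $V$ has finite $h$-length.

*Proof.* *Natural retractions.* Let $\phi:G\to S$ be any map, and let $X$ be $\phi$-null. Choose a retraction and form the composite
$$\sigma_X:S/\phi^2\otimes X\to S/\phi\otimes X\to X .$$
Given a map $X\to X'$ of $\phi$-null spectra, the two resulting maps $S/\phi\otimes X\to X'$ agree on $X$. Their difference therefore factors through $\Sigma G\otimes X$. It vanishes on $S/\phi^2\otimes X$, because $G\otimes\phi\otimes X=0$. Thus $\sigma_X$ is natural and independent of the choice. In particular $\sigma_{X\otimes Z}=\sigma_X\otimes Z$.

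*Construction and proof of (1).* Put $\ell=p^a$. Apply Corollary 3.2 to the class $w$ of Lemma 4.1, with $j=p^{a+1}$, $r=2R$ and $m=p^{a+1+2R}$. Push $z$ forward to $S/\varphi^{2\ell}\otimes S/p^{2R}$. For $X\in\mathcal N_a$, the natural retractions for $\phi=p^R$ and $\phi=\varphi^\ell$ give a natural self-map
$$z_X:X\xrightarrow{z\otimes X}S/\varphi^{2\ell}\otimes S/p^{2R}\otimes X\to X,$$
and $z_{X\otimes Z}=z_X\otimes Z$.

For $T=A$ or $BP$, the map $z\otimes T$ is $T$-linear, so it is determined by $z\otimes1=\eta\otimes w_T^m$. Hence
$$z_{T\otimes Z}\ \text{ is multiplication by }w_T^m\quad\text{whenever }T\otimes Z\in\mathcal N_a. \tag{4.1}$$
Define $f_a=z_X^{\,p^R}$. Then (1) holds with $p^{c_h}=ep^{1+3R}$.

*Proof of (2).* The spectrum $X$ is a retract of the top term of the tower
$$X_i=S/\varphi^i\otimes X,\qquad 0\le i\le\ell .$$
The fiber of $X_{i+1}\to X_i$ is $G_i=A\otimes F^{\otimes i}\otimes X$. All these spectra lie in $\mathcal N_a$.

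By (4.1), the natural transformation $\theta=f_b-f_a^{\,p^{b-a}}$ vanishes on each $G_i$. Inductively $\theta^i=0$ on $X_i$, so $\theta^\ell=0$ on $X$. By naturality $\theta$ commutes with $f_a$. Since $p^R$ divides $\binom{p^{a+R}}i$ for $0<i<\ell$, the binomial theorem gives (2).

*Proof of (3).* Choose homotopies making the maps $z_{X_i}$ into a self-map $g$ of the tower. Write the induced map on $G_i$ as $z_{G_i}+N_i$. By naturality, $N_i$ composes to zero with both $G_i\to X_{i+1}$ and $\Sigma^{-1}X_i\to G_i$. Hence $N_i^2=0$. Also $N_i$ commutes with $z_{G_i}$ and is killed by $p^R$. It follows that $g^{p^R}$ is a map of towers that equals $f_a$ on $X_\ell$ and induces $w_A^{mp^R}$ on every $G_i$.

The cofiber $G_i/f_a$ is built from $mp^R$ suspensions of $A/w_A\otimes F^{\otimes i}\otimes X$. So its $(h+1)$-length is at most $C_hp^a$ for a constant $C_h$.

Now $X_\ell/f_a^{\,l}$ is bifiltered, by the tower and by the powers of $f_a$. Its bigraded layers are suspensions of $G_i/f_a$, indexed by pairs $(i,t)$ with $0\le i<\ell$ and $0\le t<l$. The total filtration has $\ell+l-1$ layers, each the direct sum of the bigraded layers with $i+t$ fixed. The length of a direct sum is the maximum of the lengths of its summands, so the bound in (3) holds for $X_\ell/f_a^{\,l}$.

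Finally, the maps $X\to X_\ell\to X$ commute with $f_a$. The induced maps of cofibers compose to an equivalence, so $X/f_a^{\,l}$ is a retract of $X_\ell/f_a^{\,l}$. ∎

### Generalized Moore spectra

Fix $k\ge2$ and $r\ge1$. Fix a self-map $\alpha$ of $M_1=S/p^r$ inducing $v_1^\lambda$ on $BP$-homology. For odd $p$ we take $\lambda=p^{r-1}$ [Ad, CK]. For $p=2$ we only need $r=1$, and we take $\lambda=4$ [Ad].

Call a sequence $(i_1,\dots,i_k)$ of positive integers *$c$-admissible, with scales* $m_1,\dots,m_{k-1}\in\mathbb N$, if $\lambda\mid i_1$ and
$$i_h\le p^{m_h},\quad p^{m_h+c}\mid i_{h+1}\quad(1\le h<k),\qquad\quad m_h\ge2m_{h-1}\quad(1<h<k).$$

**Proposition 4.3.** *For all $c$ sufficiently large in terms of $p,k,r$, the following hold.*

*(a) For every $c$-admissible sequence there are spectra $M_1,\dots,M_k$ and self-maps $g_h$ of $M_h$, such that $g_h$ induces $v_h^{i_h}$ and $M_{h+1}=M_h/g_h$. Thus*
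$$BP_*M_h=BP_*/(p^r,v_1^{i_1},\dots,v_{h-1}^{i_{h-1}}).$$

*(b) Let $(i'_h)$ be a second $c$-admissible sequence, with scales $m_h'\ge m_h$ and spectra $M_h'$. Suppose that $i'_h=p^{m_h'}$ for $h<k$, and that $m_h'\ge2m'_{h-1}+c$ for $1<h<k$. Then there is a map from a suspension of $M_k$ to $M'_k$ inducing multiplication by $\prod_{h<k}v_h^{i_h'-i_h}$.*

*Proof.* Put $R=2^kr$. Each $M_h$ will have its identity killed by $p^{2^hr}$, and hence by $p^R$.

(a) We show by induction on $h\ge2$ that $M_h$ has $h$-length at most $p^{a_h}$. Here $a_h=m_{h-1}+b_h$, and $b_h$ is a constant independent of $c$ and of the sequence.

Take $g_1=\alpha^{i_1/\lambda}$. Then $M_2$ is built from at most $p^{m_1}$ suspensions of $M_1/\alpha$, which starts the induction.

Given $M_h$, require $c\ge b_h+c_h$, and put $g_h=f_{a_h}^{\,l}$ with $l=i_h/p^{a_h+c_h}$. If $h<k$, Theorem 4.2(3) bounds the $(h+1)$-length of $M_{h+1}$ by
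$$C_h(i_h+p^{2a_h})\le C_h(1+p^{2b_h})\,p^{m_h}.$$
This defines $b_{h+1}$.

(b) We construct maps $u_h:M_h\to M'_h$, starting from $u_1=\mathrm{id}$. A power of $\alpha$ gives $u_2$.

Let $1<h<k$, and write $a=a_h\le a'=a'_h$. Require $c\ge2b_h+c_h+R$. Then $g'_h=f_{a'}^{\,l'}$, where $l'=p^{m_h'-a'-c_h}$ is divisible by $p^{a+R}$. By Theorem 4.2(2), on $M_h$ we have $f_{a'}^{\,l'}=f_a^{\,l''}$ for some $l''$. Since $i_h'\ge i_h$, we have $l''\ge l$. Naturality gives
$$g_h'u_h=(u_hf_a^{\,l''-l})\,g_h .$$
Let $u_{h+1}$ be an induced map of cofibers. It has the stated effect on $BP$-homology. ∎

## 5. Proof of Theorem C

Fix $k\ge2$ and $r=1$, and take $c\ge2$ as in Proposition 4.3. For large $D$, put
$$m_0=0,\qquad m_k=\lfloor\log_p(D/|v_k|)\rfloor-1,\qquad\Lambda=\lfloor m_k/5^k\rfloor .$$
Choose integers $m_h\in[5^h\Lambda,\,2\cdot5^h\Lambda]$ for $1\le h<k$. Then, for $1\le h\le k$, choose $i_h\in(p^{m_h-1},p^{m_h}]$ divisible by $p^{m_{h-1}+c}$. The resulting sequences are $c$-admissible, and each one determines its scales. Their number is at least
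$$\Lambda^{k-1}\prod_{h=1}^k\tfrac12\,p^{m_h-m_{h-1}-c}=\Lambda^{k-1}2^{-k}p^{m_k-kc}\ \ge\ \kappa D(\log D)^{k-1},$$
where $\kappa>0$ is independent of $D$.

Put $m'_h=2\cdot5^h\Lambda$ and $i_h'=p^{m'_h}$. Proposition 4.3(b) maps each of our spectra $M_k$ to the single spectrum $M'_k$. Composing with $g_k\eta$ gives a class in $\pi_*M'_k$ with $BP$-Hurewicz image
$$v_1^{i'_1-i_1}\cdots v_{k-1}^{i'_{k-1}-i_{k-1}}\,v_k^{i_k}\ \in\ BP_*/(p,v_1^{i_1'},\dots,v_{k-1}^{i'_{k-1}}).$$
These are distinct nonzero monomials. Their degrees are at most $D/2+O(D^{2/5})\le D$.

The spectrum $M'_k$ has $2^k$ cells, all in nonnegative dimensions, and rank is subadditive in exact sequences. Therefore
$$2^k\sum_{i\le D}\operatorname{rk}_p\pi_i\ \ge\ \sum_{i\le D}\operatorname{rk}_p\pi_iM_k'\ \ge\ \kappa D(\log D)^{k-1}.$$
Since $k$ is arbitrary, Theorem C follows. ∎

## 6. Most Greek letter elements are nonzero

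From now on $p$ is odd. Write $H^s(M)=\mathrm{Ext}^{s,*}_{BP_*BP}(BP_*,M)$, $P_1=BP_*/p$ and $P_2=BP_*/(p,v_1)$. For a graded vector space $N$, put $\|N\|_D=\sum_{0\le t\le D}\dim N_t$. We use two classical computations.

**(F1)** For $h=1,2$ we have $H^0(P_h)=\mathbb F_p[v_h]$ and $H^0(v_h^{-1}P_h)=\mathbb F_p[v_h^{\pm1}]$. The module $H^1(v_2^{-1}P_2)$ has finite rank over $\mathbb F_p[v_2^{\pm1}]$. See [MRW, §3] and [Ra, Chapters 4–6].

**(F2)** The space $H^0(v_3^{-1}P_2/v_2^\infty)$ has a basis consisting of the elements $1/v_2^j$ for $j\ge1$, and elements $x_i^s/v_2^j$ for $i\ge0$, $p\nmid s$ and $1\le j\le a_{3,i}$. Here $|x_i|=p^i|v_3|$ and $a_{3,i}\le2p^i$ [MRW, Theorem 5.10].

**Lemma 6.1.** *Both $\|H^0(v_3^{-1}P_2/v_2^\infty)\|_D$ and $\|H^1(P_2)\|_D$ are $O(D\log D)$.*

*Proof.* A basis element of nonnegative degree has $s\ge1$. Since $|v_3|>3|v_2|$, its degree is then at least $sp^i|v_3|/3$. So $O(\log D)$ values of $i$ contribute, and each contributes $O(D)$ elements.

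The second bound follows from (F1), from the inclusion $H^0(P_2/v_2^\infty)\subset H^0(v_3^{-1}P_2/v_2^\infty)$, and from the exact sequence
$$H^0(P_2/v_2^\infty)\to H^1(P_2)\to H^1(v_2^{-1}P_2).\qquad∎$$

**Lemma 6.2.** *For $s=1,2$ there are a constant $C$ and an $\mathbb F_p[v_1]$-submodule $\mathcal T\subset H^s(P_1)$ such that $v_1^{C(t+1)}\mathcal T_t=0$ for all $t$, and $H^s(P_1)/\mathcal T$ has dimension at most one in each degree.*

*Proof.* Let $G$ be the $p$-typical formal group law over $\mathbb F_p[v_1]$ with $[p]_G(x)=v_1x^p$. Consider the extended comodule algebra
$$\Omega=BP_*BP\otimes_{BP_*}\mathbb F_p[v_1].$$
It has $H^0(\Omega)=\mathbb F_p[v_1]$ and no higher cohomology. It classifies strict isomorphisms $f:G'\to G$ from $p$-typical laws $G'$. Writing $f(x)=\sum^G_{i\ge0}t_ix^{p^i}$ with $t_0=1$, we have $\Omega=\mathbb F_p[v_1,t_1,t_2,\dots]$ [Ra, Appendix 2]. The law $G'$ is classified by a comodule algebra map $P_1\to\Omega$.

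We have
$$[p]_{G'}(x)=f^{-1}\big(v_1f(x)^p\big)\equiv v_1\sum_it_i^px^{p^{i+1}}\pmod{v_1^2}.$$
So $v_{i+1}$ maps to $v_1u_i$ for an element $u_i\equiv t_i^p\pmod{v_1}$. Thus $P_1$ embeds in the polynomial subring $K=\mathbb F_p[v_1,u_1,u_2,\dots]$, and
$$v_1^t\,(K/P_1)_t=0. \tag{6.1}$$
Moreover $\Omega_a=\mathbb F_p[v_1,t_1,\dots,t_a]$ is free of rank $p^a$ over $K_a=\mathbb F_p[v_1,u_1,\dots,u_a]$.

Composing $f$ with $[1+p]_G$ defines a comodule algebra automorphism $\psi$ of $\Omega$ that fixes $K$. The series $[(1+p)^{p^a}-1]_G(x)$ begins with a unit times $v_1^{e_{a+1}}x^{p^{a+1}}$. Hence $\psi^{p^a}$ fixes $\Omega_a$, and
$$(\psi^{p^a}-1)\,t_{a+1}=\text{unit}\cdot v_1^{e_{a+1}}. \tag{6.2}$$
So $\psi$ has order exactly $p^a$ on $\Omega_a$. Galois theory and the normality of $K_a$ give $\Omega_a^\psi=K_a$. We obtain an exact sequence of comodules
$$0\to K\to\Omega\xrightarrow{\psi-1}\Omega\to Q\to0 .$$

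Let $\omega\in\Omega$ have degree $t$, and take the least $a$ with $t<|t_{a+1}|$. Then $\omega\in\Omega_a$ and $e_{a+1}\le t+1$. By (6.2), $(\psi^{p^a}-1)(t_{a+1}\omega)$ is a unit multiple of $v_1^{e_{a+1}}\omega$. Therefore
$$v_1^{t+1}Q_t=0. \tag{6.3}$$

Since $\Omega$ has no higher cohomology and $H^0(\Omega)\subset K$, the group $H^1(K)$ embeds in $\mathbb F_p[v_1]$, and $H^2(K)$ is a quotient of $H^0(Q)$. By (6.1), $v_1^t$ annihilates the degree $t$ part of the cobar complex of $K/P_1$.

Now use the exact sequence $H^{s-1}(K/P_1)\to H^s(P_1)\to H^s(K)$. For $s=1$, take $\mathcal T$ to be the image of the first map. For $s=2$, take $\mathcal T=H^2(P_1)$: by (6.3), multiplication by $v_1^{t+1}$ moves a class of degree $t$ into the image of the first map, where it is killed by $v_1^{t+q(t+1)}$. ∎

Consider the composites of connecting homomorphisms
$$\Gamma_3:H^0(P_2/v_2^\infty)\to H^1(P_2)\to H^2(P_1),$$
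$$\Gamma_4:H^0(P_2/(v_2^\infty,v_3^\infty))\to H^1(P_2/v_2^\infty)\to H^2(P_2)\to H^3(P_1).$$
In each case the last map comes from $P_1\xrightarrow{v_1}P_1\to P_2$. The other maps come from the sequences $N\to v_h^{-1}N\to N/v_h^\infty$, and they preserve degree.

**Lemma 6.3.** *For $k=3,4$ we have $\|\ker\Gamma_k\|_D=O\big(D(\log D)^{k-3}\big)$.*

*Proof.* It suffices to bound the kernel of each map in the composite. For all but the last map, the kernel is a quotient of $H^0(v_2^{-1}P_2)$, of $H^1(v_2^{-1}P_2)$, or (only when $k=4$) of $H^0(v_3^{-1}P_2/v_2^\infty)$. So (F1) and Lemma 6.1 apply.

The kernel of the last map is $H^s(P_1)/v_1$, where $s=k-2$. By Lemma 6.2 it suffices to bound $\|\mathcal T/v_1\|_D$. Let $\mathcal T'\subset\mathcal T$ be the submodule generated in degrees at most $D$. It is finite, and by Lemma 6.2 it is concentrated in degrees $O(D)$. So
$$\|\mathcal T/v_1\|_D=\dim\mathcal T'/v_1\mathcal T'=\dim\ker(v_1|_{\mathcal T'})\le\|H^{s-1}(P_2)\|_{O(D)},$$
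because every class killed by $v_1$ comes from $H^{s-1}(P_2)$. The last term is $O(D)$ for $s=1$ by (F1), and $O(D\log D)$ for $s=2$ by Lemma 6.1. ∎

The final connecting homomorphism, to the sphere, needs a different argument. Given an admissible sequence $\mathbf i=(i_1,\dots,i_k)$, put $J_h=(p^r,v_1^{i_1},\dots,v_{h-1}^{i_{h-1}})$. Let $\delta_h$ be the connecting homomorphism of
$$0\to BP_*/J_h\xrightarrow{v_h^{i_h}}BP_*/J_h\to BP_*/J_{h+1}\to0,$$
and let $\delta_0$ be that of $BP_*\xrightarrow{p^r}BP_*\to BP_*/p^r$. Define
$$\xi(\mathbf i)=\delta_1\cdots\delta_{k-1}(v_k^{i_k})\in H^{k-1}(BP_*/p^r)_t,\qquad t=q\Big(e_ki_k-\sum_{h<k}e_hi_h\Big).$$

**Lemma 6.4.** *Suppose that $t$ has $p$-adic valuation exactly $r-1$. Then $\delta_0$ is injective on the subgroup generated by those $\xi(\mathbf i)$ of degree $t$ for which $p^{r-1}$ divides every $i_h$.*

*Proof.* We use the central automorphism $[1+p]$ of formal groups, as Burklund does for a different purpose in [Bu1, §2]. Evenly graded comodules are quasi-coherent sheaves on the $p$-local moduli stack of formal groups. So $[1+p]$ acts naturally on every such comodule, and it acts on $\Sigma^{2u}BP_*/J$ by $(1+p)^{\pm u}$. Let $\theta$ be this automorphism minus the identity.

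On $L=\Sigma^{-t}BP_*$, the map $\theta$ is a unit times $p^r$. Put $s=k-1$ and $\mathcal O=BP_*$. The class $\xi(\mathbf i)$ is a morphism $\mathcal O\to L/p^r[s]$ in the derived category. By the divisibility assumption, it is represented by a Yoneda extension on whose terms $\theta=0$.

For a complex $N$, let $\mathsf c(N)$ be the cone of $\theta:N\to N$. This defines an additive functor on the derived category, with a natural map $\beta:\mathsf c(N)\to N[1]$. On complexes with $\theta=0$ we have $\mathsf c(N)=N\oplus N[1]$, naturally in chain maps. Let
$$\iota:\mathcal O[1]\to\mathsf c(\mathcal O),\qquad \pi:\mathsf c(L/p^r[s])\to L/p^r[s]$$
be the resulting inclusion and projection. Then $\pi\,\mathsf c(\xi)\,\iota=0$ for each generator $\xi=\xi(\mathbf i)$, and hence for every $\xi$ in our subgroup.

Suppose that $\delta_0\xi=0$. Then $\xi$ is the reduction of a morphism $\tilde\xi:\mathcal O\to L[s]$. The composite $\mathsf c(L[s])\to\mathsf c(L/p^r[s])\xrightarrow{\pi}L/p^r[s]$ is a quasi-isomorphism, so $\mathsf c(\tilde\xi)\iota=0$. Hence $\tilde\xi[1]=\beta\,\mathsf c(\tilde\xi)\,\iota=0$, and so $\xi=0$. ∎

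**Corollary 6.5.** *Let $k\le4$, let $c\ge r$ be as in Proposition 4.3, and let $t$ have $p$-adic valuation $r-1$. Then $\operatorname{rk}_p\pi_{t-k}$ is at least the dimension of the span of the mod $p$ reductions $\bar\xi(\mathbf i)\in H^{k-1}(P_1)$, as $\mathbf i$ ranges over the $c$-admissible sequences of degree $t$.*

*Proof.* By Proposition 4.3(a), $v_k^{i_k}$ is a permanent cycle in the Adams–Novikov spectral sequence of $M_k$. The geometric boundary theorem [Ra, Theorem 2.3.4] states that, for a cofiber sequence that is short exact on $BP$-homology, the connecting homomorphism preserves permanent cycles. So each $\delta_0\xi(\mathbf i)\in H^k(BP_*)$ is a permanent cycle for the sphere.

By sparseness, every nonzero differential has length at least $2p-1\ge5$. So no nonzero class of filtration $k\le4$ is a boundary. By Lemma 6.4, the group generated by the $\xi(\mathbf i)$ is therefore a subquotient of $\pi_{t-k}$. It surjects onto the span of the $\bar\xi(\mathbf i)$. ∎

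## 7. Proof of Theorem A

Fix $k\in\{2,3,4\}$, and write $t=-qx$ with $x<0$. We look for many admissible solutions of
$$x=e_1i_1+\dots+e_{k-1}i_{k-1}-e_ki_k. \tag{7.1}$$

Let $c\ge1$ and $1\le h<k$. Put $e'=1$ if $h<k-1$, and $e'=e_k$ if $h=k-1$. Call $m$ *$h$-good* for an integer $y$ if there is an integer $i\in(p^{m-1},p^m]$ with
$$e_hi\equiv y\pmod{e'p^{m+c}}.$$

**Lemma 7.1.** *There is a $\kappa>0$, depending only on $p,k,c$, with the following property. Let $0\le g\le a$ and $\Lambda\ge1$. Call a multiple $y$ of $p^g$ bad if fewer than $\kappa\Lambda$ integers $m\in(a,a+\Lambda]$ are $h$-good for $y$. Then badness depends only on $y$ modulo $e'p^{a+\Lambda+c}$, and the proportion of the multiples of $p^g$ that are bad is $O(\exp(-\kappa\Lambda))$, uniformly in $g$ and $a$.*

*Proof.* Periodicity is clear. Since $e_h$ is prime to $pe'$, we may divide by it and assume that $e_h=1$.

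Choose $y$ uniformly among the multiples of $p^g$ in $[0,e'p^{a+\Lambda+c})$, and put $\vartheta=y/(e'p^{a+\Lambda+c})$. The first $\Lambda$ digits of $\vartheta$ in base $p$ are independent and uniform. An integer $m$ is good exactly when the fractional part of $p^{a+\Lambda-m}\vartheta$ lies in the fixed interval $(p^{-c-1}/e',\,p^{-c}/e']$.

Choose a word of $b$ digits such that every number in $[0,1)$ beginning with this word lies in that interval. Divide the first $\Lambda$ digits of $\vartheta$ into $\lfloor\Lambda/b\rfloor$ disjoint blocks of length $b$. Each block equals the word independently with probability $p^{-b}$, and each such block gives a different good $m$. Chernoff's bound finishes the proof. ∎

Let $\varepsilon>0$. We show that there is a $\kappa'>0$ such that, for large $D$, all but $3\varepsilon D$ of the integers $x\in[-D,-1]$ satisfy $\operatorname{rk}_p\pi_{t-k}\ge\kappa'\log D$. This implies Theorem A.

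Choose $r_0$ with $p^{-r_0}<\varepsilon$, and discard the multiples of $p^{r_0}$. For each remaining $x$, let $r-1<r_0$ be its $p$-adic valuation, which is also that of $t$. Choose $c\ge r_0$ so that Proposition 4.3 holds for all $r\le r_0$. Put $\Lambda=\lfloor\frac16\log_pD\rfloor$. All the periods used below are $O(D^{5/6})$, so the proportions in Lemma 7.1 apply on $[-2D,0]$ up to a bounded factor.

**The case $k=2$.** For all but $o(D)$ values of $x$, at least $\kappa\Lambda$ integers $m_1\in(\Lambda,2\Lambda]$ are $1$-good for $x$. Each gives an $i_1$ of valuation $r-1$, and hence an admissible solution $(i_1,i_2)$ of (7.1).

The monomials $v_2^{i_2}/v_1^{i_1}\in H^0(P_1/v_1^\infty)$ are distinct, hence linearly independent. The connecting map to $H^1(P_1)$ sends them to the classes $\bar\xi(\mathbf i)$, and it is injective in positive degrees by (F1). Corollary 6.5 gives $\operatorname{rk}_p\pi_{t-2}\ge\kappa\Lambda$.

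**The cases $k=3,4$.** By Lemma 7.1 there is an $M$, independent of $D$, such that for large $D$ all but $\varepsilon D$ values of $x$ have a $1$-good $m_1\le M$. For each such $x$, fix one $m_1$ and the corresponding $i_1\le p^M$. Then $i_1$ has valuation $r-1$, and $x_2=x-i_1$ is a multiple of $p^{m_1+c}$.

Each $m_2\in(\Lambda,2\Lambda]$ that is $2$-good for $x_2$ gives an $i_2$, which is divisible by $p^{m_1+c}$. If $k=4$, continue with $x_3=x_2-e_2i_2$, a multiple of $p^{m_2+c}$. Each $m_3\in(4\Lambda,5\Lambda]$ that is $3$-good for $x_3$ gives an $i_3$, which is divisible by $p^{m_2+c}$. Finally put
$$i_k=(e_{k-1}i_{k-1}-x_{k-1})/e_k .$$
This is a positive multiple of $p^{m_{k-1}+c}$. For large $D$, the sequence $(i_1,\dots,i_k)$ is a $c$-admissible solution of (7.1).

We now discard those $x$ for which some $x_h$ arising in this process is bad. Each $x_h$ is a multiple of $p^g$, where $g=m_{h-1}+c$, and $|x-x_h|=O(p^g)$. For each $g$ there are $O(Dp^{-g}\exp(-\kappa\Lambda))$ bad multiples of $p^g$ in $[-2D,0]$, and there are $O(\Lambda)$ values of $g$. So we discard $O(D\Lambda\exp(-\kappa\Lambda))=o(D)$ values of $x$.

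Each remaining $x$ has at least $(\kappa\Lambda)^{k-2}$ admissible solutions, all with the same $i_1$. They give distinct, hence linearly independent, monomials
$$\mu(\mathbf i)=\frac{v_k^{i_k}}{v_2^{i_2}\cdots v_{k-1}^{i_{k-1}}}\ \in\ H^0\big(P_2/(v_2^\infty,\dots,v_{k-1}^\infty)\big),$$
all of degree $u=t+qi_1$.

By naturality of connecting homomorphisms, the image of $\mu(\mathbf i)$ in $H^{k-2}(P_2)$ is the reduction of $\delta_2\cdots\delta_{k-1}(v_k^{i_k})$ modulo $(p,v_1)$. Comparing the short exact sequences for $v_1^{i_1}$ and for $v_1$ on $P_1$ then gives
$$v_1^{\,i_1-1}\,\bar\xi(\mathbf i)=\Gamma_k\,\mu(\mathbf i).$$
Corollary 6.5 now yields
$$\operatorname{rk}_p\pi_{t-k}\ \ge\ (\kappa\Lambda)^{k-2}-\dim(\ker\Gamma_k)_u .$$

By Lemma 6.3, only $O(D/\Lambda)$ degrees $0\le u\le2qD$ have $\dim(\ker\Gamma_k)_u>\frac12(\kappa\Lambda)^{k-2}$. Since $i_1\le p^M$, each such $u$ arises from at most $p^M$ values of $x$. After discarding these $o(D)$ values, we have
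$$\operatorname{rk}_p\pi_{t-k}\ge\tfrac12(\kappa\Lambda)^{k-2}.$$
In total we have discarded at most $2\varepsilon D+o(D)$ values of $x$. This proves Theorem A. ∎

## References

- [Ad] J. F. Adams, *On the groups J(X), IV*, Topology 5 (1966).
- [BM] M. Basterra, M. A. Mandell, *The multiplication on BP*, J. Topology 6 (2013).
- [BHHM] M. Behrens, M. Hill, M. J. Hopkins, M. Mahowald, *Detecting exotic spheres in low dimensions using coker J*, arXiv:1708.06854.
- [BMQ] M. Behrens, M. Mahowald, J. D. Quigley, *The 2-primary Hurewicz image of tmf*, Geom. Topol. 27 (2023).
- [BBQ] P. Bhattacharya, I. Bobkova, J. D. Quigley, *New infinite families in the stable homotopy groups of spheres*, arXiv:2404.10062.
- [BQ] I. Bobkova, J. D. Quigley, *New simple η-torsion families of elements in the stable stems*, arXiv:2410.21181.
- [Bu1] R. Burklund, *How big are the stable homotopy groups of spheres?*, with an appendix joint with A. Senger, arXiv:2203.00670.
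- [Bu2] R. Burklund, *Multiplicative structures on Moore spectra*, arXiv:2203.14787.
- [BHLS] R. Burklund, J. Hahn, I. Levy, T. M. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.
- [CK] M. C. Crabb, K. Knapp, *Adams periodicity in stable homotopy*, Topology 24 (1985).
- [DHS] E. S. Devinatz, M. J. Hopkins, J. H. Smith, *Nilpotence and stable homotopy theory I*, Ann. of Math. 128 (1988).
- [HS] M. J. Hopkins, J. H. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. 148 (1998).
- [HKX] Y. Hou, H. J. Kong, Z. Xu, *Exotic smooth structures on complex projective spaces*, arXiv:2611.08406.
- [KM] M. Kervaire, J. Milnor, *Groups of homotopy spheres I*, Ann. of Math. 77 (1963).
- [Lin] J. Lin, *Split ring spectra and second periodicity families in stable homotopy of spheres*, Topology 29 (1990).
- [Lu] J. Lurie, *Higher Algebra*.
- [MRW] H. R. Miller, D. C. Ravenel, W. S. Wilson, *Periodic phenomena in the Adams–Novikov spectral sequence*, Ann. of Math. 106 (1977).
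- [Ok] S. Oka, *Small ring spectra and p-rank of the stable homotopy of spheres*, Contemp. Math. 19 (1983).
- [Ps] P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, Invent. Math. 232 (2023).
- [Ra] D. C. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, 2nd ed., AMS Chelsea, 2004.
- [WX1] G. Wang, Z. Xu, *The triviality of the 61-stem in the stable homotopy groups of spheres*, Ann. of Math. 186 (2017).
- [WX2] G. Wang, Z. Xu, *Some extensions in the Adams spectral sequence and the 51-stem*, Algebr. Geom. Topol. 18 (2018).
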